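\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amssymb}

\def\bP{\mathbb P}
\def\bA{\mathbb A}
\def\bG{\mathbb G}
\def\bF{\mathbb F}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\cU{\mathcal U}
\def\fa{\mathfrak a}
\def\oX{\overline X}
\def\tX{\tilde X}
\def\hX{\hat X}
\def\tS{\tilde S}
\def\one{\mathbf 1}
\def\St{\operatorname{St}}
\def\ord{\operatorname{ord}}
\def\Lie{\operatorname{Lie}}
\def\Hom{\operatorname{Hom}}

\newtheoremstyle{mystyle}{}{}{\itshape}{}{\scshape}{.}{ }{}
\theoremstyle{mystyle}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\newtheoremstyle{myreview}{}{}{}{}{\scshape}{.}{ }{}
\theoremstyle{myreview}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Review}[Theorem]{}
\numberwithin{equation}{Theorem}

\begin{document}

\title[Chow Quotients of Grassmannians]{Chow Quotients of Grassmannians in All Characteristics, and the Moduli of Nine Lines}
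\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Statement of Results}

\begin{Review}
Fix an algebraically closed field $k$ of characteristic $p\ge0$. Let $X(r,n)$ be the moduli space of $n$ labelled hyperplanes in general position in $\bP^{r-1}$. It is compactified by Kapranov's Chow quotient of the Grassmannian $G(r,n)$ by the diagonal torus $H$, \cite{Ka}. We write $\tX(r,n)$ for the normalisation of this quotient and $B$ for its reduced boundary. For $r=2$ one gets $\overline M_{0,n}$. In view of the duality $r\leftrightarrow n-r$ we assume $3\le r\le n/2$.

Keel and Tevelev \cite[1.13]{KT} showed that $(\tX(r,n),B)$ is not log canonical for $r=3$, $n\ge9$, for $r=4$, $n\ge8$, and for $r=3$, $n\ge7$ when $p=2$. They conjectured that in the remaining cases $(3,6)$, $(3,7)$, $(3,8)$ it is toroidal and is the log canonical model of $X(r,n)$, and they asked what that model is in general, \cite[1.12, 1.14]{KT}. We consider:
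\end{Review}

\begin{Question}
For exactly which $(r,n,p)$ is $(\tX(r,n),B)$ log canonical? What is the log canonical model in the first case, $(3,9)$, where it fails for every $p$?
\end{Question}

The first question has a complete answer:

\begin{Theorem}\label{A}
The following are equivalent.
\begin{enumerate}
\item $(\tX(r,n),B)$ is log canonical.
\item $(\tX(r,n),B)$ is toroidal and $K+B$ is ample. In particular it is the log canonical model of $X(r,n)$.
\item $r=3$, and either $n=6$, or $n=7$ and $p\ne2$, or $n=8$ and $p\ne2,3$.
\end{enumerate}
\end{Theorem}

Thus the conjecture is false for $(3,8)$ in characteristic $3$, and this is the only exception beyond those of \cite{KT}.

\begin{Review}\textsc{Historical Remark.}
For $p=0$ the implication $(3)\Rightarrow(2)$ is due to Luxton \cite{Lu} for $n=6$, to Corey \cite{C} for $n=7$, and to Corey and Luber \cite{CL1} for $n=8$. The last two proofs rely on computer calculation in characteristic zero; for $n=8$ there are $57\,344$ cases. Corey expected his theorem on initial degenerations for $n=7$ to hold whenever $p\ne2$. The proof given here uses no computer, and treats all three values of $n$ and all characteristics together.
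\end{Review}

\begin{Review}\label{pappus}\textsc{Nine lines.}
Identify $\{1,\dots,9\}$ in any way with the affine plane over $\bF_3$, and discard one of the four classes of parallel lines. We call the nine remaining triples a \emph{Pappus set}, and the three discarded ones its \emph{missing triples}. There are $3360$ Pappus sets. A Pappus configuration is an arrangement of nine distinct lines whose multiple points form a Pappus set.

Each Pappus set determines an orbit closure in Lafforgue's toric variety $\cA$, to which $\tX(3,9)$ maps, see (\ref{splits}). Let $\fa$ be the ideal of the reduced union of these orbit closures. We call its zero set in $\tX(3,9)$ the \emph{Pappus locus}.

Recall from \cite{Te} that a subvariety of a torus is \emph{sch\"on} if it has a tropical compactification with smooth structure map. Equivalently, all its initial degenerations are smooth.
\end{Review}

\begin{Theorem}\label{B}
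Assume $p\ne2,3,5$.
\begin{enumerate}
\item $X(3,9)$ is sch\"on.
\item The normalised blowup $\hX$ of $\tX(3,9)$ along $\fa$, with its reduced boundary, is toroidal, and $K_{\hX}+B$ is ample. Thus $\hX$ is the log canonical model of $X(3,9)$.
\item $(\tX(3,9),B)$ is toroidal off the Pappus locus, and is not log canonical at any point of that locus.
\end{enumerate}
\end{Theorem}

This is new also over $\mathbb C$. Corey and Luber \cite{CL2} proved that $X(3,n)$ is not sch\"on over $\mathbb C$ for $n\ge12$ and asked about the remaining cases, noting that the methods used for $n\le8$ break down at $n=9$. Part (1) answers the first case of their question. We do not decide whether $X(3,10)$, $X(3,11)$ or $X(4,8)$ is sch\"on.

\begin{Review}\textsc{The method.}
Following Lafforgue \cite{La}, Keel and Tevelev \cite[2.21]{KT} proposed to prove toroidality by showing that $H^2$ of the log tangent bundle vanishes on each limit surface $S$. Dual to this group is a space of sections, which we call \emph{stresses}. Evaluating at the centre of the hypersimplex gives a height function on the components of $S$. On the highest component where it is nonzero, a stress gives a plane vector field of degree at most $n-5$, and for $n\le 9$ the possibilities can be listed by hand (\S\ref{s4}).

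A stress supported on one component gives a linear relation modulo $p$ among roots of $E_8$ (\S\ref{s5}). This is where the exceptional primes come from, and it gives a form of the link with exceptional root systems suggested in \cite{KT}. For $n=9$ every stress comes from a Pappus set (\S\ref{s6}), and Pappus' theorem supplies the equation that is missing from the deformation theory (\S\ref{s7}). The negative part of (\ref{A}) is in \S\ref{s3}.

Several ingredients are borrowed. Stresses of a single point--line configuration are familiar from scene analysis \cite{W}, and the roots attached to triples of points are classical \cite{DO}. The identity (\ref{papeq}) is a standard proof of Pappus' theorem \cite[Ch.~1]{RG}. For a single complex arrangement with only double and triple points, the threshold $n=9$ also follows from a bound of Dimca and Sernesi \cite{DS}. Our proof of ampleness is modelled on \cite[3.1, 9.1]{HKT}.
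\end{Review}

\section{Toric quotients and limit surfaces}\label{s2}

\begin{Review}\label{toric}\textsc{Lafforgue's variety} \cite{La}, \cite[\S2]{KT}.
Let $N=\{1,\dots,n\}$. For $|I|=r$ let $[I]$ be the Pl\"ucker coordinate, $e_I$ the corresponding vertex of the hypersimplex $\Delta(r,n)$, and $\one_I$ the function equal to $1$ at $e_I$ and to $0$ at the other vertices. For any $F\subset N$ put $x_F=\sum_{i\in F}x_i$.

$X=X(r,n)$ is closed in the torus $T$ whose characters are the Laurent monomials in the $[I]$ of degree zero in each index. The cones $\sigma$ of the normal $T$-toric variety $\cA$ correspond to the coherent tilings of $\Delta(r,n)$ by matroid polytopes. The cone consists of the convex functions $\psi$ that are affine on each tile, modulo affine functions. Let $O_\sigma\subset U_\sigma$ be its orbit and its affine chart. The closure $\oX$ of $X$ in $\cA$ is projective, and its normalisation is $\tX$.

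For a tile $P_v$, let $\psi_v$ be the affine function that agrees with $\psi$ on $P_v$. Matroid tilings are unimodular, so $\psi\mapsto\psi(e_I)-\psi_v(e_I)$ defines a character $t_{v,I}$, up to a unit on $U_\sigma$. It is regular on $U_\sigma$, and is a unit iff $e_I\in P_v$. For any character,
\begin{equation}\label{chars}
\textstyle\prod[I]^{n_I}=\text{unit}\cdot\prod t_{v,I}^{n_I}.
\end{equation}
\end{Review}

\begin{Review}\label{structure}\textsc{The structure map.}
Let $\cA'\to\cA$ be a proper birational map of normal toric varieties, and $Y$ the closure of $X$ in $\cA'$. The \emph{structure map} is the multiplication $\mu:T\times Y\to\cA'$. For a closed point $y\in Y$ consider the scheme $F_y=\{t\in T\mid ty\in Y\}$ and its tangent space $\Theta_y\subset\Lie T$ at $1$. The fibre of $\mu$ through $(1,y)$ is isomorphic to $F_y$, so $\dim\Theta_y\ge\dim X$.

If $\mu$ is smooth, then $X$ is sch\"on, $(Y,B)$ is normal and toroidal, and the $\Theta_y$ are the fibres of its log tangent bundle, \cite[1.4]{Te}. In this case $K_Y+B$ is the pullback of the Pl\"ucker polarisation under the \emph{Gauss map} $y\mapsto\Theta_y$.
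\end{Review}

\begin{Lemma}\label{smooth}
If $\dim\Theta_y\le d:=\dim X$, then $\mu$ is smooth along $T\times\{y\}$.
\end{Lemma}

\begin{proof}
Choose $d$ functions near $(1,y)$ whose differentials span the cotangent space of the fibre. The resulting map to $\cA'\times\bA^d$ is unramified at $(1,y)$. Source and target are varieties of the same dimension, so the map is dominant. As the target is normal, it is \'etale there, \cite[I.9.5]{SGA}.
\end{proof}

\begin{Review}\label{surface}\textsc{The limit surface.}
Let $r=3$, and let $y\in\oX\cap O_\sigma$ be a closed point. We use the following facts from \cite[Ch.~4, 5]{La} and \cite[2.7--2.19, 8.5--8.12]{KT}.

(a) Over $\cA$ there is a flat family of subschemes of Pl\"ucker space, equivariant for rescaling of the Pl\"ucker coordinates. Over $\oX$ it lies in $G(3,n)$. Let $S$ be the locus, in the fibre over $y$, of subspaces containing $e=(1,\dots,1)$. These $S$ are reduced connected surfaces with boundary $B_S$. They form a flat family with general fibre $\bP^2$. Let $\cU$ and $Q$ be the tautological subbundle and quotient bundle on $S$, and put $\Omega=(\cU/e)^\vee$. Then $\omega_S(B_S)=\det\Omega$.

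(b) The components $S_v$ of $S$ correspond to the tiles $P_v$. Each tile is the matroid polytope of an arrangement $C_v$ of $n$ lines $\{f_i=0\}$, with repetitions allowed, four of which are in general position. If $V\subset k^n$ is the corresponding subspace, then $S_v$ is the closure of $\{u^{-1}V\mid u\in V\cap\bG_m^n\}$. If $y$ is the limit of a one parameter family of arrangements, then each $C_v$ is the limit of that family in suitable coordinates.

We identify each distinct line of $C_v$ with the set $A\subset N$ of indices it carries, and call $|A|$ its \emph{size}. A line of size one is \emph{single}. For an intersection point $q$, let $m_q$ be the number of distinct lines through $q$, and $I_q$ the set of their indices. We call $q$ \emph{multiple} if $m_q\ge3$.

(c) Let $\tS_v$ be the blowup of $\bP^2$ at the multiple points, $E_q$ the exceptional curves, and $D$ the reduced preimage of the lines. There is a map $\tS_v\to S_v$ under which $\Omega$ pulls back to $\Omega^1(\log D)$. It is an isomorphism, except in the \emph{special} case where some line joins two multiple points $q,q'$ and every other line passes through $q$ or $q'$. Then that line is contracted and $S_v=\bP^1\times\bP^1$.

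(d) The uncontracted components of $D$ correspond to facets of $P_v$: a line $A$ gives the facet inequality $x_A\le1$, and $E_q$ gives $x_{I_q}\le2$. Single lines lie in $B_S$. Every other uncontracted line $A$ is glued to the curve $E_q$ with $I_q=N\setminus A$ on the adjacent component, and every $E_q$ arises in this way.

The \emph{trace} of a line $A$ is the partition of $N\setminus A$ by intersection points with $A$. The trace of $E_q$ is the partition of $I_q$ into lines. Glued curves have the same trace. The gluing matches their marked points, and the forms $d\log(f_i/f_j)$ for $i,j\in N\setminus A$.
\end{Review}

\begin{Review}\label{splits}\textsc{Splits.}
A triple $J\subset N$ is a \emph{split} at $y$ if $J=I_q$ for a multiple point $q$ of some component $v_J$. The component on the other side of $E_q$ is then the arrangement of four general lines, namely the three elements of $J$ and the line $N\setminus J$. Its tile is the \emph{cap} $\{x_J\ge2\}$, a pyramid with apex $e_J$. So $v_J$ is unique, and $J$ is dependent on every component except its cap. Two splits share at most one index, since otherwise each would be independent on the cap of the other.

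A tile contained in a cap has at most four distinct lines, and so equals the cap. Hence the orbits of $\cA$ whose tilings contain the nine caps of a given Pappus set form an orbit closure. These are the orbit closures of (\ref{pappus}).

Put $t_J=t_{v_J,J}$. If $\psi\in\sigma$, then replacing $\psi$ by $\psi_{v_J}$ on the cap subtracts a multiple of $\one_J$, and gives a function in $\sigma$ on which $t_J$ has order zero. Therefore
\begin{equation}\label{product}
U_\sigma=\bA^{\{\text{splits}\}}\times U',
\end{equation}
with $U'$ toric. The coordinates on the first factor are the $t_J$, and they are dual to the cocharacters $\one_J$.
\end{Review}

\section{Singularities of $(\tX(r,n),B)$}\label{s3}

Here we prove $(1)\Rightarrow(3)$ of (\ref{A}). As in \cite[\S3]{KT} we look for strata of the wrong dimension. We also use non-reduced strata.

\begin{Lemma}\label{bad}
Let $C$ be a configuration of $n$ hyperplanes with connected matroid, whose dependent $r$-subsets $J_1,\dots,J_m$ pairwise share at most $r-2$ indices. Let $G'\subset G(r,n)$ be the open set where all other Pl\"ucker coordinates are nonzero, and $Z\subset G'$ the subscheme $[J_1]=\dots=[J_m]=0$. Then $G'/H$ is a smooth open subset of $\oX$, with boundary $\sum\{[J_i]=0\}$.

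If a component of $Z$ has codimension less than $m$, or is generically non-reduced, then $(\tX,B)$ is not log canonical at any point in the closure of its image.
\end{Lemma}

\begin{proof}
The polytope of $C$ and the polytopes $\{x_{J_i}\ge r-1\}$ tile the hypersimplex, and the cone $\sigma$ of this tiling is spanned by the $\one_{J_i}$, \cite[2.27, 3.8]{KT}. So $U_\sigma$ is the quotient, by the free action of $H$, of the part of Pl\"ucker space where only the $[J_i]$ may vanish. This proves the first claim.

Work at the generic point in $G'/H$ of the given component, which has codimension $c\le m$. If $c<m$, its blowup has log discrepancy at most $c-m<0$. If $c=m$, the $m$ equations do not generate the maximal ideal. So for suitable regular parameters they lie in $(z_1^2,z_2,\dots,z_m)$. The blowup with weights $(1,2,\dots,2)$ then has log discrepancy at most $(2m-1)-2m<0$.
\end{proof}

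\begin{proof}[Proof of $(1)\Rightarrow(3)$]
The existence of $C$ and of a component as in (\ref{bad}) is preserved by duality. It is also preserved by adding a general hyperplane, which changes $Z/H$ by a smooth surjection and does not change its equations. So four examples suffice. We describe them as point configurations in the dual space.

\emph{$(3,9)$, any $p$.} Pappus configurations are determined by two triples of collinear points. They form an irreducible surface, of codimension $8$, while $m=9$.

\emph{$(4,8)$, any $p$.} Take four general lines through a point of $\bP^3$, and two general points on each. There are $m=6$ coplanar quadruples. These configurations depend on $3+8+8-15=4$ moduli, so the codimension is at most $5$.

\emph{$(3,7)$, $p=2$.} The Fano plane has $m=7$, while $\dim X=6$.

\emph{$(3,8)$, $p=3$.} Number the columns of
$$
\begin{pmatrix}1&0&0&1&0&1&1&1\\0&1&0&1&1&1&a&0\\0&0&1&0&1&a&a-1&a-1\end{pmatrix}
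$$
by $\mathbb Z/8$. Seven of the minors $[i,i+1,i+3]$ vanish identically, and the eighth is $\pm(a^2-a+1)=\pm(a+1)^2$. At $a=-1$ these are the only vanishing minors; this is the M\"obius--Kantor configuration. The first five columns contain a projective frame, so $a=-1+\epsilon$ is a nonzero tangent vector to $Z/H$. As $m=8=\dim X$, either $Z/H$ has positive dimension at this point, or the point is isolated and non-reduced.
\end{proof}

\section{Stresses}\label{s4}

From now on $r=3$ and $6\le n\le9$. We assume $p\ne2$ if $n\ge7$, $p\ne3$ if $n\ge8$, and $p\ne5$ if $n=9$. Fix $y\in\oX\cap O_\sigma$, with limit surface $S$.

\begin{Definition}
A \emph{stress} is a section of $\Omega\otimes\det\Omega$ on $S$ that vanishes along $B_S$. The stresses form a vector space $\St$.
\end{Definition}

\begin{Review}\textsc{Heights.}
Fix $\psi$ in the relative interior of $\sigma$. The \emph{height} of a component $v$ is $-\psi_v(\frac3n,\dots,\frac3n)$. Given a nonzero section $s$ of a vector bundle on $S$, call $v$ \emph{highest} if it has maximal height among the components on which $s\ne0$.

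Call a line $A$ \emph{heavy} if $|A|\ge n/3$. Call a point $q$ heavy if it is multiple with $|I_q|\ge 2n/3$, or if it is the crossing of two heavy lines. The other lines and points, and the corresponding curves, are \emph{light}. Since $C_v$ contains four lines in general position, there are at most two heavy lines, and
\begin{equation}\label{H}
\text{every heavy point lies on every heavy line.}
\end{equation}
Indeed, otherwise all lines but one would pass through the point. A \emph{level curve} is an uncontracted line with $|A|=n/3$, or a curve $E_q$ with $|I_q|=2n/3$.
\end{Review}

\begin{Lemma}\label{top}
Let $s\ne0$ be a section of a vector bundle on $S$ that vanishes on $B_S$, and let $v$ be highest. Then $s$ vanishes on all light curves of $\tS_v$. If $s$ is nonzero on a level curve, the component across that curve is also highest.
\end{Lemma}

\begin{proof}
Let $v'$ be adjacent to $v$ across the facet $x_F\le j$, where $j=1$ or $2$. By convexity $\psi_{v'}-\psi_v=c(x_F-j)$ with $c>0$. So the height of $v'$ exceeds that of $v$ by $c(j-3|F|/n)$. This is positive across a light curve, and then $s$ vanishes on $S_{v'}$. It is zero across a level curve.

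Single lines lie in $B_S$, so only a contracted light line $A$ remains. Here $|I_q|+|I_{q'}|=n+|A|<4n/3$, so $q$ or $q'$ is light. Hence $s$ vanishes at the point to which $A$ is contracted.
\end{proof}

\begin{Proposition}\label{tangent}
$\dim\Theta_y\le 2n-8+\dim\St$.
\end{Proposition}

\begin{proof}
Let $\tilde\Theta$ be the preimage of $\Theta_y$ in the Lie algebra of the big torus of Pl\"ucker space. It has dimension $\dim\Theta_y+n-1$. By (\ref{surface})(a), each $\xi\in\tilde\Theta$ is an $H$-invariant vector field that is tangent to $G(3,n)$ along the fibre over $y$. So it gives a section of $\mathcal Hom(\cU,Q)$ on $S$. Evaluating on $e$ gives a linear map $\tilde\Theta\to H^0(S,Q)$.

This map is injective. Indeed, the value at $u^{-1}V$ is $u^{-1}\xi_V(u)$, where $\xi_V\in\Hom(V,k^n/V)$ is the value of $\xi$ at $V$. If this is always zero then $\xi_V=0$. So $\xi$, as a function on the vertices, is constant on each tile. Hence it is constant, and $\xi=0$.

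On the general fibre $Q\simeq\cO(1)^{n-3}$. So $\chi(Q)=3(n-3)$ by flatness, and
$$
\dim\Theta_y\le h^0(Q)-(n-1)\le 2n-8+h^1(Q).
$$
A nonzero section of $\omega_S$ would give, by (\ref{top}), a nonzero $2$-form on $\bP^2$ with simple poles on at most two lines. So $H^2(\cO_S)=0$, and since $\chi(\cO_S)=1$, also $H^1(\cO_S)=0$. The sequence $0\to\Omega^\vee\to\cO_S^{n-1}\to Q\to0$ now embeds $H^1(Q)$ in $H^2(\Omega^\vee)$. By Serre duality the latter is dual to $H^0(\Omega\otimes\omega_S)$, which is contained in $\St$.
\end{proof}

\begin{Review}\label{fields}\textsc{Vector fields.}
Let $v$ be highest for a stress $s\ne0$. Let $l$ be the number of distinct lines of $C_v$, $a$ the number of heavy lines, and $a_q$ the number of heavy lines through $q$. Put $\epsilon_q=1$ if $q$ is heavy, and $\epsilon_q=0$ if not. On $\tS_v$ we have
$$
\textstyle\det\Omega=\cO(l-3)\bigl(-\sum(m_q-2)E_q\bigr),\qquad \Omega=T(-\log D)\otimes\det\Omega.
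$$
Dividing $s$ by the equations of the light curves, we get a nonzero section of
$$
\textstyle T(-\log D)\otimes\cO(l+a-6)\bigl(-\sum(m_q+a_q-3-\epsilon_q)E_q\bigr).
$$
This is a vector field $\theta$ on $\bP^2$ of \emph{degree} $\delta=l+a-5$, that is, a triple of forms of degree $\delta$ modulo multiples of the Euler field. It is tangent to all the lines, and at each intersection point
\begin{equation}\label{order}
\ord_q\theta\ge m_q+a_q-2-\epsilon_q.
\end{equation}
At a double point this holds simply because $\theta(q)=0$. At a multiple point, the inequality is strict if $s$ vanishes along $E_q$ to higher order than (\ref{top}) requires. The stress vanishes on a heavy line $\{f=0\}$ iff $\theta/f$ is a vector field tangent to that line.

We use three elementary facts about a nonzero field $\theta$ of degree $\delta$.

(a) If $\theta$ is tangent to four lines in general position, then $\delta\ge2$. So if $\delta\le1$, all its tangent lines but at most one are concurrent, \cite[8.9]{KT}.

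(b) On a tangent line $\{f=0\}$, either $\theta$ has exactly $\delta+1$ zeros, or $\theta=f\theta'$ with $\theta'$ tangent to the other tangent lines of $\theta$.

(c) If $\delta+2$ tangent lines pass through $q$, then $\theta=g\,\partial_q$. Here $\partial_q$ is the field of degree zero given by $q$, and $g$ is a form of degree $\delta$ that vanishes on each tangent line missing $q$. Moreover $\ord_q\theta=1+\ord_qg$. To see this, take independent linear forms $f,f'$ vanishing at $q$. The form $f\theta(f')-f'\theta(f)$ has degree $\delta+1$ and vanishes on $\delta+2$ lines, so it is zero.
\end{Review}

\begin{Lemma}\label{quad}
Let $p\ne2$. Let $\theta\ne0$ have degree $2$ and be tangent to six lines, no four concurrent. Then these are the lines joining four general points, and $\theta$ is tangent to the conics through these points. It has isolated zeros, has order one at the four points, and is tangent to no other line.
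\end{Lemma}

\begin{proof}
By (a), $\theta$ has no nonconstant factor. By (b), each of the six lines contains at most three intersection points. So it contains two triple points and one double point, and the lines form a complete quadrangle.

The restriction of $\theta$ to any of the lines has three prescribed simple zeros. This gives the order at the vertices, and shows that $\theta$ is unique up to a scalar. So $\theta$ is the field defined by the pencil of conics. On a tangent line, the pencil gives a function of degree at most two with zero derivative. This function is constant, so the line is a component of a conic of the pencil.
\end{proof}

\begin{Proposition}\label{types}
Let $v$ be highest for a stress $s\ne0$. Either $C_v$ has no heavy lines or points \emph{(type 0)}, or $n=9$ and $C_v$ is one of the following.
\begin{enumerate}
\item[I.] Two lines of size $3$, and three single lines that meet at a point off the first two.
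\item[II.] One line of size $3$, and six single lines forming a complete quadrangle. The field $\theta$ is tangent to the conics through its vertices.
\item[III.] A complete quadrangle with one line of size $4$ and five single lines.
\end{enumerate}
In types \emph{I--III}, $s$ is nonzero on every level curve, and $\ord_q\theta=1$ at every multiple point with $|I_q|=3$.
\end{Proposition}

\begin{proof}
By (a), $l+a\ge7$. Since $l+a\le n$, we have $n\ge7$. So heavy lines have size at least $3$, and $l+2a\le n$. Thus $a=0$, or $a=1$ and $l\in\{6,7\}$, or $a=2$ and $l=5$.

Suppose $m_q\ge\delta+2$. By (c), $\ord_q\theta\le1+\delta-(l-m_q)=m_q+a-4$. Comparing with (\ref{order}) gives $a-a_q+\epsilon_q\ge2$. For $a\le1$ this contradicts (\ref{H}). Hence
\begin{equation}\label{mult}
m_q\le l+a-4\quad\text{if } a\le1.
\end{equation}
If $a=0$, it follows that $|I_q|\le n-4<2n/3$, and we have type 0.

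Otherwise let $\{f=0\}$ be a heavy line, and $b$ the number of heavy points on it. Summing (\ref{order}) along this line gives at least $(l-1)+(a-1)-b=\delta+3-b$ zeros. So $f$ divides $\theta$ if $b\le1$.

\emph{Case $a=2$.} Here $n=9$, $\delta=2$, and $b=1$ on both heavy lines by (\ref{H}). So $\theta=ff'\partial_q$, and the three single lines pass through $q$. No heavy line passes through $q$, since four of the five lines are in general position. This is type I. The last assertions follow from the formula for $\theta$.

\emph{Case $a=1$, $b\le1$.} Write $\theta=f\theta'$, where $\theta'$ has degree $l-5$ and is tangent to the $l-1$ light lines. If $l=6$, four of these are concurrent by (a), contrary to (\ref{mult}). So $l=7$ and $n=9$. Suppose four light lines pass through $q$. Then $f(q)\ne0$ by (\ref{mult}), and $q$ is light by (\ref{H}). So (\ref{order}) gives $\ord_q\theta'\ge2$, whereas (c) gives $\ord_q\theta'=1$. Therefore (\ref{quad}) applies to $\theta'$, and we have type II.

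As $\theta'$ is not tangent to the heavy line, $s$ is nonzero on it. At a heavy point, $\ord_q\theta=2$ is the bound in (\ref{order}), so $s$ is nonzero on $E_q$. At the other vertices $\ord_q\theta=1$.

\emph{Case $a=1$, $b\ge2$.} Let $q,q'$ be heavy points on the heavy line $A$. As $n\ge8$, we have $|I_q|,|I_{q'}|\ge6$. If $l=7$, then $|A|=3$, and three single lines pass through each of $q,q'$. This is the special case, with $S_v=\bP^1\times\bP^1$ and $\Omega\otimes\det\Omega=\cO(4,2)\oplus\cO(2,4)$. No nonzero section vanishes on three fibres of each ruling.

So $l=6$, and $m_q=m_{q'}=3$ by (\ref{mult}). One line misses both points, so $n\ge|I_q|+|I_{q'}\setminus A|+1\ge9$. Equality must hold, and likewise with $q,q'$ exchanged. Thus $|A|=4$, and (\ref{quad}) gives type III. At $q$ and $q'$ the order of $\theta$ is one, which is the bound in (\ref{order}). So $s$ is nonzero on $E_q$ and $E_{q'}$.
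\end{proof}

\section{A single arrangement, and $E_8$}\label{s5}

On a highest component of type 0, a stress vanishes on all of $D$. So it is a section of $\Omega^1(\log D)\otimes K_{\tS_v}$.

\begin{Proposition}\label{single}
Suppose $\Omega^1(\log D)\otimes K_{\tS_v}$ has a section $s\ne0$. Then $C_v$ has nine distinct lines, and there is a Pappus set of triple points $q$ such that $s|_{E_q}\ne0$.
\end{Proposition}

\begin{proof}
Label the distinct lines $L_i=\{f_i=0\}$ by a subset of $\{1,\dots,9\}$, and represent each multiple point $q$ by a vector.

\emph{Step 1: the linear equations.} Consider the sequence
$$
\textstyle 0\to T(-\log D)\to T(-\log\sum E_q)\to\bigoplus N_{L_i/\tS_v}\to0.
$$
The middle term pushes forward to the sheaf of vector fields on $\bP^2$ vanishing at the multiple points, with no higher direct image. Also $N_{L_i/\tS_v}=\cO_{L_i}(1)(-\sum_{q\in L_i}q)$. Therefore $H^2(T(-\log D))$ is the cokernel of the differential of the incidence equations $f_i(q)=0$. By duality, $s$ corresponds to scalars $\omega_{iq}$, indexed by the incidences and not all zero, such that
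\begin{equation}\label{omega}
\textstyle\sum_i\omega_{iq}f_i=0\quad\text{for each }q,\qquad\sum_q\omega_{iq}q=0\quad\text{for each }i.
\end{equation}
Up to a nonzero factor, $\omega_{iq}$ is the value at $L_i\cap E_q$ of the residue of $s$ along $L_i$.

Call the nonempty sets $J_q=\{i\mid\omega_{iq}\ne0\}$ \emph{blocks}. If $J_q$ is a block then $s|_{E_q}\ne0$. By (\ref{omega}), a block has at least three elements, and each of its elements lies in at least three blocks. Two blocks share at most one element. In particular there are at least seven blocks.

\emph{Step 2: a cubic.} Let $F\ne0$ be any cubic form on the dual plane that vanishes at all the $f_i$; one exists as $l\le9$. If $q\in L_i$, the linear forms $q$ and $dF(f_i)$ both vanish at $f_i$. So $q\wedge dF(f_i)=c_{iq}f_i$ for a scalar $c_{iq}$. Put $\gamma_{iq}=\omega_{iq}c_{iq}$. Then $\sum_q\gamma_{iq}=0$ by (\ref{omega}).

If the linear form $q$ divides $F$, then $\gamma_{iq}=0$. If it does not, then $m_q=3$. Assume in this case that $J_q$ is a block, and write $g_1,g_2,g_3$ for the three vectors $\omega_{iq}f_i$. They sum to zero, and $q\wedge dF(g_i)=\gamma_{iq}g_i$. On their span, $F(\alpha g_1+\beta g_2)=c\,\alpha\beta(\alpha-\beta)$ with $c\ne0$, so
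$$
dF(g_1)(g_2)=dF(g_2)(g_3)=dF(g_3)(g_1)=c.
$$
Since also $g_1\wedge g_2=g_2\wedge g_3=g_3\wedge g_1$, the number $\gamma_{iq}=\gamma_q$ is nonzero and independent of $i$.

Let $\Gamma$ be the set of blocks for which $q$ does not divide $F$. It omits at most three blocks. We have shown that $\sum_\Gamma\gamma_qe_{J_q}=0$ in $k^9$, with all $\gamma_q\ne0$. Here $e_J$ denotes the indicator vector of $J$.

The vectors $\alpha_q=e_{J_q}-\frac13(1,\dots,1)$ are roots of the lattice $E_8\supset A_8$, and $\langle\alpha_q,\alpha_{q'}\rangle=|J_q\cap J_{q'}|-1$. Make $\Gamma$ a graph by joining disjoint blocks. The Gram matrix of the $\alpha_q$ is then the Cartan matrix $M$ of $\Gamma$. If $p\ne3$, we obtain
\begin{equation}\label{roots}
\textstyle\sum\gamma_q=0,\qquad\sum\gamma_q\alpha_q=0\ \text{ in }E_8\otimes k,\qquad M\gamma=0.
\end{equation}

\emph{Step 3: at most eight labels.} Suppose the blocks involve at most eight labels. If a block had four or more elements, each of them would split the four remaining labels into two pairs, in different ways. There are only three ways. So all blocks are triples, each label involved lies in exactly three, and there are seven or eight blocks.

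Seven blocks form a Fano configuration, which forces $p=2$. Among eight blocks, each is disjoint from exactly one other. Then $\Gamma$ is a subgraph of $4A_2$. If $p\ne2,3$ then $M$ is invertible, contrary to (\ref{roots}). Since seven labels require $n\ge7$ and eight require $n\ge8$, our assumptions on $p$ exclude both cases.

\emph{Step 4: nine labels.} Now $n=l=9$, and $p=0$ or $p\ge7$. As $M$ is positive semidefinite, the components of $\Gamma$ are finite or affine Dynkin diagrams, of total rank at most $8$.

The null vector $(n_q)$ of an affine component satisfies $\sum n_qe_{J_q}=\frac h3(1,\dots,1)$, where $h=\sum n_q$ is the Coxeter number. So $3\mid h$, and the component is one of
$$
\tilde A_2,\ \tilde D_4,\ \tilde A_5,\ \tilde E_6,\ \tilde D_7,\ \tilde E_7,\ \tilde A_8,\ \tilde E_8.
$$
For these, $p$ divides neither $h$ nor the determinant of the finite type. So on such a component $\gamma$ is a multiple of the null vector.

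A finite component has determinant divisible by $p$, so it is $A_6$ with $p=7$. The other components would then be affine, and (\ref{roots}) would make the simple roots of $A_6$ dependent in $E_8\otimes k$. This is impossible, because $A_6$ has squarefree discriminant and so is primitive in $E_8$. Thus all components are affine. There are at least two, since $\sum\gamma_q=0$ and $p\nmid h$.

They are not $\tilde D_4+\tilde D_4$. For if they were, the two central blocks would cover five labels. Each of the eight outer blocks misses one central block and meets the other once, so it would contain a pair of the remaining four labels. There are only six such pairs. By the rank bound, one component is therefore $\tilde A_2$. It consists of three disjoint blocks, which we call the rows.

Repeat the argument with $F$ the product of the three corresponding linear forms. The new graph $\Gamma$ omits the rows, and its roots are orthogonal to theirs, so its rank is at most $6$. Hence it also has a component $\tilde A_2$, which gives three columns.

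Every other multiple point is now a transversal of this $3\times3$ grid, that is, a permutation. Each cell lies on one even and one odd permutation, and any even and odd permutation share a cell. Each label lies in a third block. So the blocks include all three even permutations or all three odd ones. With the rows and columns, these form a Pappus set.
\end{proof}

\section{Nine lines}\label{s6}

In this section $n=9$.

\begin{Review}
Let $J=I_q$ be a split and $s$ a stress. On the cap, $s$ vanishes on three of the four lines, so it is a section of $T_{\bP^2}(-3)$ and is zero. Thus on $\tS_{v_J}$ it vanishes on $E_q$ and on the three lines of $J$. Near $E_q$ it is therefore a section of $\Omega\otimes K_{\tS_{v_J}}$. On $E_q$ this bundle is $\cO\oplus\cO(-1)$, so restriction to $E_q$ gives a linear form
$$
\rho_J:\St\to k.
$$
By (\ref{fields}), $\rho_J(s)\ne0$ if $v_J$ is highest for $s$ and $\ord_q\theta=1$.
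\end{Review}

\begin{Theorem}\label{nine}
For every stress $s\ne0$ there is a Pappus set $\Pi$ of splits such that $\rho_J(s)\ne0$ for all $J\in\Pi$. Moreover, either the components $v_J$, $J\in\Pi$, all coincide, or some missing triple $Z$ of $\Pi$ is independent on all of them.
\end{Theorem}

If some highest component has type 0, this is (\ref{single}). So assume all highest components have types I--III. By (\ref{types}) and (\ref{top}), crossing a level curve leads from one highest component to another, and $\rho_J(s)\ne0$ for every split $J$ on a highest component.

Divide type I into I$'$ and I$''$, according as the crossing of the heavy lines is a double or a triple point. The level curves, and the sizes of the parts of their traces, are as follows.
$$
\begin{array}{c|c|c}
\text{type}&\text{level lines}&\text{level curves }E_q\\ \hline
\mathrm I'&\text{two, }(3,1,1,1)&\text{none}\\
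\mathrm{II}&\text{one, all parts at most }3&\text{at most one, }(3,1,1,1)\\
\mathrm I''&\text{two, }(4,1,1)&\text{none}\\
\mathrm{III}&\text{none}&\text{two, }(4,1,1)
\end{array}
$$
A level line is glued to a level curve $E_q$ with the same trace. So in type II the level line must have trace $(3,1,1,1)$, which means that there is a heavy point. There are two cases, (\ref{triangle}) and (\ref{hexagon}).

\begin{Review}\label{triangle}\textsc{Types $\mathrm I'$ and II: a triangle.}
Start from a highest component $v_0$ of one of these types. Let $A_0$ be a level line, $A_1$ the part of size $3$ in its trace, and $A_2$ the remaining triple. Read the indices of the $A_i$ modulo $3$.

Crossing level lines repeatedly, we reach components $v_1,v_2,v_3$ of type II, where $v_i$ has heavy line $A_i$ and heavy point $A_i\cup A_{i+1}$. All four tiles contain the codimension two face $x_{A_0}=x_{A_1}=x_{A_2}=1$. Near its general point, the last three are the cones $x_{A_i}\le1\le x_{A_{i+2}}$, and these cover a neighbourhood. So $v_3=v_0$. Let $o\in S$ be the point of the three components where the heavy line meets the level curve $E_q$.

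On $v_i$ the heavy line passes through one base point $q$ of the pencil of conics $\phi$. Thus it and $E_q$ are both sections of $\phi$, and $\phi$ identifies them. This identification fixes $o$, and takes the point marked by a line of $A_{i+1}$ to the point marked by the opposite line of the quadrangle, which belongs to $A_{i+2}$. Composing the three identifications gives an automorphism $\tau$ of $\bP^1$, which fixes $o$ and permutes three other points.

We claim that $\tau$ is the identity. Let $\nu$ be a generator of $\det\Omega$ on $S$ near $o$, and write $s=\eta\otimes\nu$. On each of the three components $\eta=g\,d\phi$ for a rational function $g$, because $\theta$ is tangent to the pencil. Neither $s$ nor $d\phi$ vanishes on a curve through $o$, by (\ref{types}) and (\ref{quad}). So $g$ is a unit at $o$.

Thus $\eta$ is a regular $1$-form on each component near $o$. Its pullbacks to a double curve from the two sides agree, by (\ref{surface})(d). They are nonzero at $o$, and the formula $\eta=g\,d\phi$ shows that their values at $o$ correspond under our identifications. So $\tau$ has derivative $1$ at $o$. It has order at most $3$ and $p\ne2,3$, which proves the claim.

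We can therefore number the elements $a_{i1},a_{i2},a_{i3}$ of each $A_i$ compatibly with the three identifications. The vertices of the quadrangles other than the heavy points then give the nine splits $\{a_{ij},a_{i+1,j'},a_{i+1,j''}\}$, where $\{j,j',j''\}=\{1,2,3\}$. They form a Pappus set. Its missing triples $\{a_{0j},a_{1j},a_{2j}\}$ are independent on each $v_i$. This proves (\ref{nine}) in this case.
\end{Review}

\begin{Review}\label{cross}\textsc{Cross-ratios.}
Given three indices $z_0,z_1,z_2$, numbered modulo $3$, and two further indices $g,h$, put
$$
u_j(g,h)=\frac{[z_j\,g\,h]\,[z_0\,z_1\,z_2]}{[z_j\,z_{j+1}\,g]\,[z_j\,h\,z_{j+2}]}.
$$
Let $g^0,g^1,g^2$ be the coordinates of $f_g$ in the basis $f_{z_0},f_{z_1},f_{z_2}$, and put $\pi_j(g)=g^{j+1}/g^{j+2}$. Then on $X$,
\begin{equation}\label{pi}
1+u_j(g,h)=\pi_j(g)/\pi_j(h),\qquad\pi_0(g)\pi_1(g)\pi_2(g)=1.
\end{equation}
\end{Review}

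\begin{Review}\label{hexagon}\textsc{Types $\mathrm I''$ and III: a hexagon.}
Crossing level curves, we get a doubly infinite sequence $\dots,w_i,v_i,w_{i+1},\dots$ of highest components, with $w_i$ of type III and $v_i$ of type I$''$. Matching the traces gives the following description, in which the $R_i$ are pairs of indices.

The component $w_i$ has a heavy line $W_i$, heavy points $W_i\cup R_{i-1}$ and $W_i\cup R_i$, and one further line $z_i$. It has two splits. Each consists of $z_i$, an element of $R_{i-1}$ and an element of $R_i$.

The component $v_i$ has heavy lines $R_{i-1}\cup z_i$ and $R_{i+1}\cup z_{i+1}$, a single line $c_i$ through their crossing, and the split $R_i\cup c_i$. Finally,
$$
W_i=R_{i+1}\cup\{z_{i+1},c_i\}=R_{i-2}\cup\{z_{i-1},c_{i-1}\}.
$$
Fix a one parameter family of arrangements with limit $y$. By (\ref{surface})(b), the limit of a character of $T$ can be computed on any component where its denominator is nonzero.

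\emph{The period is three.} Put
$$
A=R_{-1}\cup z_0=W_1\setminus c_0,\qquad A'=R_2\cup z_2=W_1\setminus c_1.
$$
Two of the three pairs in $A$ lie in splits whose third element is in $R_0$. Two of the three pairs in $A'$ lie in splits whose third element is in $R_1$. As $R_0\cap R_1=\emptyset$ and distinct splits share at most one index, $A\ne A'$. So $A\cap A'=A\setminus c_1$ is a pair.

Suppose it is not $R_{-1}$. Then $R_{-1}=\{c_1,b\}$ and $A\cap A'=\{b,z_0\}$. Take $g\in R_1$ and $h\in R_0$, and consider the four points cut on the line $g$ by $c_1,b,z_0,h$. On $w_0$ the only coincidence among them is of $c_1$ with $b$. On $v_1$ it is of $b$ with $z_0$. So their cross-ratio has two different limits, a contradiction.

Hence $R_{-1}=A\cap A'$, and by symmetry $R_2=A\cap A'$. It follows that $z_0=c_1$ and $z_2=c_0$. The same holds after any shift of the indices. So $R_i$ and $z_i$ have period $3$, and $c_i=z_{i+2}$.

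\emph{The monodromy.} Write $R_i=\{g_i,h_i\}$ so that the splits are
\begin{equation}\label{hexsplits}
\{z_i,g_{i-1},g_i\},\qquad\{z_i,h_{i-1},h_i\},\qquad\{z_{i+2},g_i,h_i\}.
\end{equation}
Write $\alpha\sim\beta$ if $\alpha/\beta\to1$ along our family.

On $w_i$ the trace of the line $z_i$ has parts $\{g_{i-1},g_i\}$, $\{h_{i-1},h_i\}$ and $W_i$, and $W_i$ contains $z_{i+1},z_{i+2}$. Therefore
$$
u_i(g_i,h_i)\to0,\qquad u_i(g_i,h_i)\sim u_i(g_{i-1},h_{i-1}).
$$
Next,
$$
\frac{u_{i+2}(g_i,h_i)}{u_i(g_i,h_i)}=\frac{[z_{i+2}\,g_i\,h_i]\,[z_i\,z_{i+1}\,g_i]\,[z_i\,h_i\,z_{i+2}]}{[z_i\,g_i\,h_i]\,[z_{i+2}\,z_i\,g_i]\,[z_{i+2}\,h_i\,z_{i+1}]}\to0,
$$
since on $v_i$ the first bracket of the numerator vanishes and the denominator does not. By (\ref{pi}), $\prod_j(1+u_j(g_i,h_i))=1$. So $u_{i+1}(g_i,h_i)\sim-u_i(g_i,h_i)$, and hence $u_{i+1}(g_{i+1},h_{i+1})\sim-u_i(g_i,h_i)$.

After three steps, $u_0(g_3,h_3)\sim-u_0(g_0,h_0)$. As $p\ne2$, we cannot have $g_3=g_0$. So $g_3=h_0$.

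Consequently (\ref{hexsplits}) is a Pappus set, with missing triples $\{z_0,z_1,z_2\}$, $\{g_0,g_2,g_4\}$ and $\{h_0,h_2,h_4\}$. The triple $Z=\{g_0,g_2,g_4\}$ has one element in each $R_i$, so it is independent on every $v_i$ and every $w_i$. This completes the proof of (\ref{nine}).\qed
\end{Review}

\section{The log canonical model}\label{s7}

Here we finish the proofs of (\ref{A}) and (\ref{B}). We begin with positivity.

\begin{Proposition}\label{gauss}
Let $Y\subset\cA'$ be as in (\ref{structure}), with smooth structure map. Any curve $C\subset Y$ contracted by the Gauss map is contracted by $Y\to\oX$.
\end{Proposition}

\begin{proof}
The schemes $F_c\subset T$, $c\in C$, form a smooth family, and all have the same tangent space at $1$. In suitable formal coordinates at $1$ they are graphs of power series over that tangent space. The coefficients are regular functions on the complete curve $C$, so they are constant. Hence the irreducible component of $F_c$ through $1$ does not depend on $c$.

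Let $O\subset\cA'$ be the orbit containing the general point of $C$. Let $W$ be the component of the smooth scheme $Y\cap O$ that contains $C\cap O$. For $c\in C\cap O$, the component of $F_c$ through $1$ is $\{t\mid tc\in W\}$. So every $t\in T$ carrying one point of $C\cap O$ to another preserves $W$. Therefore $C\cap O$ lies in an orbit $O'\subset W$ of a subtorus.

Let $O$ map to $O_\sigma\subset\cA$. In each three-term Pl\"ucker relation $m_1+m_2+m_3=0$, at least two terms, say $m_1$ and $m_2$, have minimal order on the interior of $\sigma$. Then $\chi=m_1/m_2$ is a unit on $U_\sigma$, while $m_3/m_2$ is either identically zero or nowhere zero on $O_\sigma$. So on $\oX\cap O_\sigma$ the function $\chi$ is either constant or omits the value $-1$. A unit on a torus that omits a nonzero value is constant. Thus all these $\chi$ are constant on $O'$.

By \cite[Theorem 4.4]{HJJS}, the fan of matroid tilings of $\Delta(3,n)$ coincides with the fan defined by recording the minimal terms of all three-term relations. So the characters $\chi$ span $\sigma^\perp$ over $\mathbb Q$. Hence $O'$ maps to a point of $O_\sigma$.
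\end{proof}

\begin{proof}[Proof of (\ref{A})]
The implication $(2)\Rightarrow(1)$ is clear, and $(1)\Rightarrow(3)$ was proved in \S\ref{s3}. Assume (3). By (\ref{types}) and (\ref{single}), $\St=0$ at every point of $\oX$. By (\ref{tangent}) and (\ref{smooth}), the structure map of $\oX$ is smooth. So $\oX=\tX$ is toroidal. The Gauss map is finite by (\ref{gauss}), so $K+B$ is ample.
\end{proof}

\begin{Review}\textsc{The Pappus equation.}
Now let $n=9$. Let $\Pi$ be a Pappus set with missing triples $Z=\{z_0,z_1,z_2\}$, $Z'$ and $Z''$. Each $J\in\Pi$ has the form $\{z_j,g,h\}$ with $g\in Z'$ and $h\in Z''$. Put $u_J=u_j(g,h)$. Each pair $\{z_j,g\}$ and each pair $\{z_j,h\}$ lies in exactly one $J$. So by (\ref{pi}),
\begin{equation}\label{papeq}
\textstyle\prod_{J\in\Pi}(1+u_J)=1\quad\text{on }X.
\end{equation}

Suppose $\Pi$ consists of splits at $y\in\oX\cap O_\sigma$. The brackets in the denominator of $u_J$ are nonzero on $v_J$. So by (\ref{chars}),
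\begin{equation}\label{uJ}
u_J=\text{unit}\cdot t_J\cdot t_{v_J,Z}.
\end{equation}
In particular $u_J$ is regular on $U_\sigma$ and vanishes at $y$. For a split $J'$, the order of $u_J$ along $\one_{J'}$ is the exponent of $[J']$ in $u_J$. This is $1$ if $J'=J$ or $J'=Z$, and is $0$ otherwise.
\end{Review}

\begin{Lemma}\label{cases}
$\St\ne0$ iff the splits at $y$ contain a Pappus set. In that case one of the following holds.
\begin{enumerate}
\item They contain exactly one Pappus set, and $\dim\St=1$.
\item They are the twelve lines of an affine plane, all lying on a single component, and $\dim\St\le2$.
\end{enumerate}
For every Pappus set $\Pi$ of splits, $Z$ can be chosen so that $u_J/t_J$ is independent of $J\in\Pi$, up to units on $U_\sigma$.
\end{Lemma}

\begin{proof}
One direction is (\ref{nine}). Conversely, suppose $\Pi$ consists of splits and $\St=0$. Then $\mu$ is smooth, hence open, at $(1,y)$. So $\oX$ meets the orbit whose cone is spanned by eight of the nine $\one_J$. On this orbit exactly one $u_J$ is nonzero, contrary to (\ref{papeq}).

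Two splits share at most one index, so all the splits are lines of the affine plane that contains $\Pi$. If $\Pi$ is the only Pappus set among them, then by (\ref{nine}) any $\rho_J$ with $J\in\Pi$ is injective.

Otherwise all twelve lines are splits. Every Pappus set among them contains one of any two non-parallel lines $J,J'$, so $(\rho_J,\rho_{J'})$ is injective. A missing triple is now a split, so it is dependent on each $v_J$. Hence the first alternative of (\ref{nine}) holds, and the missing triples are triple points of the same component.

In both cases the last claim follows from (\ref{nine}) and (\ref{uJ}).
\end{proof}

\begin{proof}[Proof of (\ref{B})]
Let $\cA'$ be the normalised blowup of $\cA$ along $\fa$, and let $Y$ be the closure of $X$ in $\cA'$. Take $\hat y\in Y$ over $y\in\oX\cap O_\sigma$. Then $\Theta_{\hat y}\subset\Theta_y$. We show that $\dim\Theta_{\hat y}\le10=\dim X$. If $\fa$ does not vanish at $y$, this follows from (\ref{cases}) and (\ref{tangent}).

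Otherwise let $\Lambda\subset\Lie T$ be the span of the $\one_J$, for $J$ a split. The corresponding subgroups fix $y$, so $\Lambda\subset\Theta_y$. Suppose $\Pi$ is a Pappus set of splits, and $J_0\in\Pi$ is such that $t_{J_0}$ divides $t_J$ at $\hat y$ for all $J\in\Pi$. Choose $Z$ as in (\ref{cases}). Then
$$
\textstyle\bigl(\prod_{J\in\Pi}(1+u_J)-1\bigr)\big/u_{J_0}
$$
is regular on $\cA'$ near $\hat y$, and vanishes on $Y$. On the orbit of $\hat y$ it equals $\sum u_J/u_{J_0}$. Differentiating along the orbit gives a linear form $\kappa_\Pi$ on $\Lie T$ that vanishes on $\Theta_{\hat y}$. Since $\sum u_J/u_{J_0}$ vanishes at $\hat y$, the restriction of $\kappa_\Pi$ to $\Lambda$ is
\begin{equation}\label{kappa}
\textstyle\kappa_\Pi\bigl(\sum\xi_J\one_J\bigr)=\sum_{J\in\Pi}(u_J/u_{J_0})(\hat y)\,\xi_J.
\end{equation}
Here $u_J/u_{J_0}$ is $t_J/t_{J_0}$ times a unit on $U_\sigma$.

In case (1) of (\ref{cases}), $\fa=(t_J)_{J\in\Pi}$ on $U_\sigma$. So a suitable $J_0$ exists, and $\kappa_\Pi$ is nonzero on $\Lambda$. As $\dim\Theta_y\le11$, we get $\dim\Theta_{\hat y}\le10$.

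In case (2), let $\fa_1,\dots,\fa_4$ be generated by the $t_J$ in the four parallel classes. Then $\fa=\sum_{i<j}\fa_i\fa_j$ on $U_\sigma$. At $\hat y$ it is generated by some $t_{J_0}t_{J_0'}$, with $J_0$ and $J_0'$ not parallel. Let $\Pi$ omit the class of $J_0'$, and let $\Pi'$ omit the class of $J_0$. Then $t_{J_0}$ divides $t_J$ for $J\in\Pi$, and $t_{J_0'}$ divides $t_J$ for $J\in\Pi'$. By (\ref{kappa}), the forms $\kappa_\Pi,\kappa_{\Pi'}$ take the values $(1,0)$ on $\one_{J_0}$ and $(0,1)$ on $\one_{J_0'}$. As $\dim\Theta_y\le12$, again $\dim\Theta_{\hat y}\le10$.

By (\ref{smooth}), the structure map of $Y$ is smooth. So $X(3,9)$ is sch\"on, and $Y$ is normal and toroidal. In particular $Y=\hX$.

\emph{Ampleness.} By (\ref{gauss}), it is enough to show that the Gauss map is finite on the fibre of $Y\to\oX$ over each $y$ as above. The dimension count shows that $\Theta_{\hat y}$ is cut out in $\Theta_y$ by $\kappa_\Pi$, or by $\kappa_\Pi$ and $\kappa_{\Pi'}$. So $\Theta_{\hat y}\cap\Lambda$ determines the normalised forms (\ref{kappa}). These determine the values at $\hat y$ of the ratios $t_J/t_{J_0}$ for $J\in\Pi$, and in case (2) also of $t_J/t_{J_0'}$ for $J\in\Pi'$. The ratios generate the corresponding chart of the blowup over $U_\sigma$. Hence only finitely many $\hat y$ over $y$ have a given image under the Gauss map.

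\emph{The singular locus.} Off the Pappus locus $\tX=Y$, which is toroidal. In case (2), $y$ is an arrangement of nine lines with $12>\dim X$ triple points, and (\ref{bad}) shows that the pair is not log canonical there.

In case (1), $\hat y$ lies on the exceptional divisor of $\cA'$ over the orbit closure of $\Pi$. The structure map of $Y$ is open, so $\hat y$ is a limit of points of $Y$ in the dense orbit of that divisor. These points map to Pappus configurations. So the image of $\hat y$ in $\tX$ lies in the closure of a surface of Pappus configurations, where the pair is not log canonical by \S\ref{s3}. Since $Y\to\tX$ is surjective, this proves (3).
\end{proof}

\end{document}
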